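\documentclass[reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\BL}{\mathrm{BL}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Lipschitz multilinear Kakeya and restriction]{Multilinear Kakeya and restriction estimates under Lipschitz perturbations}
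\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The multilinear Kakeya inequality for $\nu$-Lipschitz curves in $\R^n$, $n\geq 3$, loses a power of the scale. We show that the optimal power is $\nu^2$, up to a factor of $\log(1/\nu)$. The method gives polynomially small losses for all Brascamp--Lieb data, and for multilinear restriction to Lipschitz submanifolds, including its localised form. We also show that the endpoint inequality for integral curves of vector fields with modulus of continuity $(\log 1/r)^{-\alpha}$ holds if and only if $\alpha>1/2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $V$ be a subspace of $\R^n$, and write $P$ and $\pi$ for the orthogonal projections onto $V$ and $V^\perp$. A \textit{$\nu$-slab over $V$} is a set
\[
 T=\{x\in\R^n : |\pi x-\Gamma(Px)|\leq 1\},\qquad \Gamma\colon V\to V^\perp \textrm{ a $\nu$-Lipschitz map.}
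\]
Set $Q_R:=[-R,R]^n$. Let $\varepsilon_n(\nu)$ be the infimum of all $\varepsilon\geq0$ for which
\begin{equation}\label{eq: MK}
 \int_{Q_R}\prod_{j=1}^n\Big(\sum_{T\in\T_j}\chi_T\Big)^{\frac1{n-1}}\leq C_\varepsilon R^{\varepsilon}\prod_{j=1}^n(\#\T_j)^{\frac1{n-1}}
\end{equation}
holds for all $R\geq1$ and all finite families $\T_j$ of $\nu$-slabs over $\R e_j$.

For straight tubes, \eqref{eq: MK} is due to Bennett--Carbery--Tao \cite{BCT} when $\varepsilon>0$ and to Guth \cite{Guth10} when $\varepsilon=0$. The Brascamp--Lieb versions of these results \cite{BBFL, Zhang} drive the multilinear restriction theory. As Beltran--Duncan--Hickman \cite{BDH} showed, this includes the localised estimates of Bejenaru \cite{Bejenaru}. Recently He--Jian \cite{HJ} obtained the endpoint inequality for $C^{1,1}$ curves and fibres, confirming a conjecture of Tao \cite{Tao}; see also the independent work of Brazitikos--Carbery \cite{BC}.

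Much less is known at lower regularity. Guth \cite[Theorem 7]{Guth15} proved that $\varepsilon_n(\nu)\to0$ as $\nu\to0$. His argument loses a constant whenever the scale grows by a factor $1/\nu$, and so it gives
\begin{equation}\label{eq: Guth}
 \varepsilon_n(\nu)\lesssim \frac{1}{\log(1/\nu)}.
\end{equation}
In the other direction, He--Jian \cite[Proposition 3.1]{HJ} showed that \eqref{eq: MK} fails with $\varepsilon=0$ when $n\geq3$. They also record an announcement of Cs\"ornyei and Jones that the Lipschitz inequality fails near the critical exponent. Here we determine $\varepsilon_n(\nu)$ up to a logarithm.

\subsection{Brascamp--Lieb data}
Let $L_j\colon\R^n\to\R^{n_j}$ be linear surjections and $p_j\in(0,1]$ for $1\leq j\leq k$. Put $V_j:=\ker L_j$, with associated projections $P_j$ and $\pi_j$. We use the following facts from \cite{BCCT}. The Brascamp--Lieb constant $\BL(\bL,\bp)$ is finite if and only if
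\begin{equation}\label{eq: finite}
 \dim W\leq\sum_{j=1}^kp_j\dim L_jW
\end{equation}
for all subspaces $W$, with equality for $W=\R^n$. A subspace giving equality is \textit{critical}. We call the tuple $(V_j)$ \textit{geometric} if
\begin{equation}\label{eq: geometric}
 \sum_{j=1}^kp_j\pi_j=I.
\end{equation}
A datum with finite constant is extremisable if and only if some linear change of variables makes $(V_j)$ geometric. This is the case when $\{0\}$ and $\R^n$ are the only critical subspaces.

\begin{definition}
Suppose $\BL(\bL,\bp)<\infty$. The \textit{depth} $D$ of the datum is $1$ if it is extremisable. Otherwise, $D$ is the length of a fixed maximal chain $\{0\}=W_0\subsetneq\dots\subsetneq W_D=\R^n$ of critical subspaces. In all cases $D\leq n$.
\end{definition}

\subsection{Main results}
Our first theorem replaces \eqref{eq: Guth} by a power of $\nu$.

\begin{theorem}\label{thm: Kakeya}
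Let $(\bL,\bp)$ have finite constant and depth $D$. There exists $C$ such that, for $0<\nu\leq1$ and $R\geq1$,
\[
 \int_{Q_R}\prod_{j=1}^k\Big(\sum_{T\in\T_j}c_T\chi_T\Big)^{p_j}\leq C_\nu R^{C\nu^{2/D}}\prod_{j=1}^k\Big(\sum_{T\in\T_j}c_T\Big)^{p_j}
\]
whenever $\T_j$ is a finite family of $\nu$-slabs over $V_j$ and $c_T\geq0$. If $D=1$, then $C_\nu$ may be taken independent of $\nu$.
\end{theorem}

The datum in \eqref{eq: MK} is geometric, and for it the exponent $2$ is sharp.

\begin{theorem}\label{thm: sharp}
For $n\geq3$ and $0<\nu\leq1/2$,
\[
 \frac{\nu^2}{\log(1/\nu)}\lesssim\varepsilon_n(\nu)\lesssim\nu^2 .
\]
\end{theorem}

We turn to restriction. A \textit{$\nu$-Lipschitz graph normal to $V$} is a set $S=\{\xi+\varphi(\xi):\xi\in V^\perp,\ |\xi|\leq1\}$, where $\varphi\colon V^\perp\to V$ is $\nu$-Lipschitz. Its extension operator is
\[
 E_Sf(x):=\int_{\xi\in V^\perp,\ |\xi|\leq1}e^{ix\cdot(\xi+\varphi(\xi))}f(\xi)\,\ud\xi .
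\]

\begin{theorem}\label{thm: Fourier}
Let $(\bL,\bp)$ have finite constant and depth $D$. Set $q_j:=2p_j$ and $\beta:=\min\{1,q_1,\dots,q_k\}$. There exists $C$ such that, if $0<\nu\leq 1$ and $S_j$ is a $\nu$-Lipschitz graph normal to $V_j$, then for $R\geq1$,
\[
 \int_{Q_R}\prod_{j=1}^k|E_{S_j}f_j|^{q_j}\leq C_\nu R^{C\nu^{2\beta/D}}\prod_{j=1}^k\|f_j\|_2^{q_j}.
\]
\end{theorem}

The gain from localisation in \cite{Bejenaru, BDH} survives at this regularity.

\begin{theorem}\label{thm: local}
Let $2\leq k\leq n$, $q:=\frac2{k-1}$ and $\beta:=\min\{1,q\}$. Let $V_1,\dots,V_k$ be linearly independent subspaces with $\dim V_j=1+m_j$, and let $N_j\subseteq V_j$ be lines. There exists $C$ with the following property. Let $0<\nu\leq1$, and let $S_j$ and $S_j'$ be $\nu$-Lipschitz graphs normal to $N_j$ and $V_j$, respectively. If $R^{-1}\leq\mu_j\leq1$ and $f_j$ is supported on the part of $S_j$ within distance $\mu_j$ of $S_j'$, then
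\[
 \int_{Q_R}\prod_{j=1}^k|E_{S_j}f_j|^{q}\leq C_\nu R^{C\nu^{2\beta}}\prod_{j=1}^k\mu_j^{m_jq/2}\|f_j\|_2^{q}.
\]
\end{theorem}

Finally, we consider curves with a continuous tangent. Fix $\alpha>0$ and set
\[
 \omega(r):=\big(\log(e+1/r)\big)^{-\alpha},\qquad \nu_0:=1/(100n).
\]
Let $K(\delta)$ be the best constant in
\begin{equation}\label{eq: curved}
 \int_{Q_1}\prod_{j=1}^n\Big(\sum_{T\in\T_j}\chi_T\Big)^{\frac1{n-1}}\leq K(\delta)\,\delta^n\prod_{j=1}^n(\#\T_j)^{\frac1{n-1}},
\end{equation}
where $\T_j$ consists of $\delta$-neighbourhoods of graphs of maps $\Gamma\colon\R\to e_j^\perp$ with $|\Gamma'|\leq\nu_0$ and $|\Gamma'(s)-\Gamma'(s')|\leq\omega(|s-s'|)$. Let $K^{\mathrm{fr}}(\delta)$ be the best constant when instead the curves in $\T_j$ are integral curves of a vector field $v_j$. Here the constant is to be uniform over all frames $(v_1,\dots,v_n)$ with
\begin{equation}\label{eq: frame}
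 v_j\cdot e_j=1,\qquad |v_j-e_j|\leq\nu_0,\qquad |v_j(x)-v_j(x')|\leq\omega(|x-x'|).
\end{equation}
Integral curves of such fields may branch and merge.

\begin{theorem}\label{thm: modulus}
Let $n\geq3$.
\begin{enumerate}[a)]
\item $\sup_{0<\delta<1}K^{\mathrm{fr}}(\delta)<\infty$ if and only if $\alpha>1/2$.
\item If $\alpha<1/2$, then for all sufficiently small $\delta$,
\[
 \frac{(\log1/\delta)^{1-2\alpha}}{\log\log1/\delta}\lesssim\log K(\delta)\lesssim(\log1/\delta)^{1-2\alpha}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
We record the limits of these results.\medskip

\noindent a) They fall short of the endpoint problem suggested by \cite{BBFL, BDH}, which is to remove the factor $R^\varepsilon$ for all smooth submanifolds and all data. We do not settle that problem.\medskip

\noindent b) We do not know which bound in Theorem~\ref{thm: sharp} is the true order. We do not claim that the powers of $\nu$ in Theorems~\ref{thm: Fourier} and~\ref{thm: local}, or in Theorem~\ref{thm: Kakeya} for $D>1$, are optimal.\medskip

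\noindent c) The example behind Theorem~\ref{thm: modulus} shows that $K(\delta)$ is unbounded for $\alpha\leq1/2$. We do not determine whether it is bounded for $\alpha>1/2$.
\end{remark}

\subsection{Proof sketch}
We run the heat flow of Carlen--Lieb--Loss \cite{CLL} and Bennett--Carbery--Christ--Tao \cite{BCCT} on densities $u_j$ which are not constant along $V_j$. Heat flow was applied to Kakeya problems in \cite{BCT, Tao}. The derivative of $\int\prod_ju_j^{p_j}$ is the usual sum of squares, plus an error which at first sight has size $\nu$. One integration by parts rewrites this error in terms of the Laplacian of $u_j$ along $V_j$.

For Lipschitz slabs, that Laplacian is the divergence of a field which has size $\nu$ and is \textit{perpendicular} to $V_j$. A second integration by parts pairs this field with exactly the vector whose square is available. Completing the square leaves an error of size $\nu^2$. For extension operators we instead bound the Laplacian of $\sqrt{u_j}$ directly from the Fourier support, without passing through a Kakeya inequality.

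The lower bounds use two lattices in parallel planes, rotated by small opposite angles. The idea of gaining a factor $1+\nu^2$ from opposite rotations in different layers is taken from the laminate of He--Jian \cite[\S3]{HJ}. Our arithmetic version realises this gain within a range of scales polynomial in $1/\nu$, which is what gives a rate.

\subsection{Notational conventions}
We write $A\lesssim B$ if $A\leq CB$, where $C$ depends only on $n$, the datum and $\alpha$. Further dependence is indicated by a subscript. The Gaussian of variance $t$ is $\gamma_t(x):=(2\pi t)^{-n/2}e^{-|x|^2/2t}$. We let $\Delta_V$ denote the Laplacian along $V$, and put $|\bp|:=\sum_jp_j$. Equality in \eqref{eq: finite} for $W=\R^n$ gives
\begin{equation}\label{eq: scaling}
 \sum_{j=1}^kp_j\dim V_j=n(|\bp|-1),\qquad\textrm{and so}\qquad|\bp|\geq1 .
\end{equation}
Theorems~\ref{thm: Kakeya}, \ref{thm: Fourier} and~\ref{thm: local} are trivial with a loss of $R^{O(1)}$. We may therefore assume in their proofs that $\nu$ is small.

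\section{Heat flow for perturbed data}

\subsection{Reduction to geometric data}
We first move a general datum close to a geometric one. Changes of variables with polynomially bounded distortion are used for a similar purpose in \cite{BBBCF}.

\begin{lemma}\label{lem: reduction}
Let $(\bL,\bp)$ have finite constant and depth $D$. There is a geometric tuple $(V_j^0)$, with the same exponents, such that for each $0<\nu\leq1$ some invertible matrix $A$ satisfies
\begin{align*}
 \dist(x,V_j)\leq\nu|x|&\quad\Longrightarrow\quad\dist(Ax,V_j^0)\lesssim\nu^{1/D}|Ax|,\\
 \dist(\xi,V_j^\perp)\leq\nu|\xi|&\quad\Longrightarrow\quad\dist(A^{-\top}\xi,(V_j^0)^\perp)\lesssim\nu^{1/D}|A^{-\top}\xi|.
\end{align*}
If $D=1$, then $A$ is independent of $\nu$.
\end{lemma}

\begin{proof}
For extremisable data there is nothing to prove. Otherwise, choose subspaces $H_i$ with $W_i=H_1\oplus\dots\oplus H_i$. Let $V_{j,i}$ be the projection of $V_j\cap W_i$ to $H_i$. Identifying $H_i$ with $W_i/W_{i-1}$, this is the kernel of the induced map $W_i/W_{i-1}\to L_jW_i/L_jW_{i-1}$.

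Subtract the equality for $W_{i-1}$ from \eqref{eq: finite}. This shows that the induced datum on $H_i$ has finite constant. By maximality of the chain, it has no non-trivial critical subspace. After a fixed linear change of variables, the $H_i$ are therefore orthogonal and each tuple $(V_{j,i})_j$ is geometric in $H_i$. Hence the spaces $V_j^0:=\bigoplus_iV_{j,i}$ form a geometric tuple.

Let $\lambda:=\nu^{-1/D}$ and let $A$ act as $\lambda^i$ on $H_i$. If $v\in V_j\cap W_i$, then $\lambda^{-i}Av$ differs from the $H_i$ component of $v$ by $O(|v|/\lambda)$. Thus $AV_j$ is within $O(1/\lambda)$ of $V_j^0$, and the same holds for their orthogonal complements. The condition number of $A$ is $\lambda^{D-1}$. Both claims follow, since $\lambda^{D-1}\nu=\lambda^{-1}=\nu^{1/D}$.
\end{proof}

\subsection{An identity}
Suppose now that $(V_j)$ is geometric. Let $\sigma_j$ be non-zero positive measures on $\R^n$ of polynomial growth, and set
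\[
 u_j=u_{j,t}:=\sigma_j*\gamma_t,\qquad \Pi=\Pi_t:=\prod_{j=1}^ku_{j,t}^{p_j}.
\]
For fixed $x$ and $t$, let $\E_j$ be the average over $z$ with respect to $\gamma_t(x-z)\,\ud\sigma_j(z)/u_j(x)$, and let $Z:=(x-z)/\sqrt t$. Then
\begin{equation}\label{eq: derivatives}
 \nabla\log u_j=-t^{-1/2}\,\E_jZ,\qquad \nabla^2\log u_j=t^{-1}(\mathrm{Cov}_jZ-I)\geq-t^{-1}I .
\end{equation}
Moreover $\E_je^{|Z|^2/4}=2^{n/2}u_{j,2t}/u_{j,t}$, and Jensen's inequality gives $\E_j(1+|Z|)^4\lesssim(\E_je^{|Z|^2/4})^{p_j}$. Since $u_{i,t}\lesssim u_{i,2t}$ for each $i$, we obtain
\begin{equation}\label{eq: moments}
 \Pi_t\,\E_j(1+|Z|)^4\lesssim\Pi_{2t}.
\end{equation}

\begin{proposition}\label{prop: identity}
Let $a_j:=\pi_j\nabla\log(u_j/\Pi)$. For $\eta\in C_c^\infty(\R^n)$,
\[
 2\frac{\ud}{\ud t}\int\eta\Pi=\sum_{j=1}^kp_j\int\eta\Pi\Big(|a_j|^2+2\frac{\Delta_{V_j}u_j}{u_j}-\frac{|P_j\nabla u_j|^2}{u_j^2}\Big)+O\Big(t^{-1/2}\int|\nabla\eta|\,\Pi_{2t}\Big).
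\]
\end{proposition}

\begin{proof}
Write $w_j:=\nabla\log u_j$ and $g:=\sum_jp_jw_j=\nabla\log\Pi$. We integrate by parts twice below. The terms in which a derivative falls on $\eta$ are acceptable by \eqref{eq: derivatives} and \eqref{eq: moments}, and we omit them.

Since $2\partial_tu_j/u_j=\dv w_j+|w_j|^2$,
\[
 2\frac{\ud}{\ud t}\int\eta\Pi=\int\eta\Pi\Big(\sum_jp_j|w_j|^2-|g|^2\Big).
\]
Expand $|a_j|^2=|\pi_j(w_j-g)|^2$, and use \eqref{eq: geometric} together with $\sum_jp_j\pi_jw_j=g-\sum_jp_jP_jw_j$. This gives
\[
 \sum_jp_j|w_j|^2-|g|^2=\sum_jp_j\big(|a_j|^2+|P_jw_j|^2-2\,g\cdot P_jw_j\big).
\]
As $\Pi g=\nabla\Pi$, we may replace $-g\cdot P_jw_j$ under the integral by $\dv(P_jw_j)$. This equals $\Delta_{V_j}u_j/u_j-|P_jw_j|^2$, and the result follows.
\end{proof}

\subsection{Lipschitz graphs}
For a Lipschitz map $\Gamma\colon V_j\to V_j^\perp$, let $\sigma_\Gamma$ be the image of Lebesgue measure on $V_j$ under $y\mapsto y+\Gamma(y)$.

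\begin{proposition}\label{prop: graphs}
Let each $\sigma_j$ be a finite positive combination $\sum c_\Gamma\sigma_\Gamma$. Let $0\leq\eta\in C^\infty_c(\R^n)$, $t>0$ and $\nu\lesssim1$. Suppose that each $\Gamma$ satisfies
\[
 \|D\Gamma(y)\|\leq\nu\big(1+t^{-1/2}|x-y-\Gamma(y)|\big)
\]
for all $x\in\supp\eta$ and almost every $y$. Then
\[
 t\frac{\ud}{\ud t}\int\eta\Pi_t\geq-C\int\big(\nu^2\eta+t^{1/2}|\nabla\eta|\big)\Pi_{2t}.
\]
\end{proposition}

\begin{proof}
Fix $j$, and take orthonormal coordinates $(y_i)$ on $V_j$. Define the $V_j^\perp$-valued fields
\[
 J_i(x):=\sum_\Gamma c_\Gamma\int_{V_j}\gamma_t(x-y-\Gamma(y))\,\partial_i\Gamma(y)\,\ud y,\qquad X:=\sum_i\partial_iJ_i .
\]
The integral of $\partial_{y_i}[\gamma_t(x-y-\Gamma(y))]$ over $V_j$ vanishes. Therefore
\[
 \partial_iu_j=-\dv J_i\qquad\textrm{and}\qquad\Delta_{V_j}u_j=-\dv X .
\]
By hypothesis, $|X|+|P_j\nabla u_j|\lesssim\nu t^{-1/2}u_j\,\E_j(1+|Z|)^2$. Since $X=\pi_jX$, integration by parts gives
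\[
 \int\eta\Pi\,\frac{\Delta_{V_j}u_j}{u_j}=-\int\eta\Pi\;a_j\cdot\frac X{u_j}+\int\Pi\,\nabla\eta\cdot\frac X{u_j}.
\]
Insert this in Proposition~\ref{prop: identity}, and use $|a_j|^2-2a_j\cdot X/u_j\geq-|X/u_j|^2$. The remaining terms are controlled by \eqref{eq: moments}.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm: Kakeya})]
Suppose first that $(V_j)$ is geometric. We may assume that every slab meets $Q_R$ and that $\sum_{T\in\T_j}c_T=1$. Let $\sigma_j:=\sum_Tc_T\sigma_{\Gamma_T}$, so that $\sum_Tc_T\chi_T\lesssim u_{j,1}$. Put
\[
 B(s):=\sup_{t\geq s}\int_{\R^n}\Pi_t .
\]
For $t\geq R^2$ we have
\[
 u_{j,t}(x)\lesssim t^{-n_j/2}\exp\big(-c(|\pi_jx|-\nu|x|-CR)_+^2/t\big).
\]
Since $\max_j|\pi_jx|\gtrsim|x|$, $\sum_jp_jn_j=n$ and $\nu$ is small, it follows that
\begin{equation}\label{eq: top}
 B(R^2)\lesssim1 .
\end{equation}
As $\gamma_s\leq(t/s)^{n/2}\gamma_t$ for $s\leq t$, each $B(s)$ is finite. Integrate Proposition~\ref{prop: graphs} in $t$ and let $\eta$ increase to $1$. This gives
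\[
 B(s)\leq B(R^2)+C\nu^2\int_s^{R^2}B(t)\,\frac{\ud t}t,\qquad s\leq R^2 .
\]
By Gr\"onwall's inequality, $B(1)\lesssim R^{2C\nu^2}$, as required.

In general, apply the matrix $A$ of Lemma~\ref{lem: reduction}. The chords of the image of each graph make an angle $O(\nu^{1/D})$ with $V_j^0$. So the image lies in an $O(\nu^{1/D})$-Lipschitz graph over $V_j^0$. The widths of the slabs and the size of the cube change by factors depending only on $A$, and the preceding argument applies.
\end{proof}

\section{Fourier extension}

\subsection{Adapted densities}
We say that $F\in L^2(\R^n)$ is \textit{$(V,\nu,\delta)$-adapted} if
\[
 |P(\zeta-\zeta')|\leq\nu|\pi(\zeta-\zeta')|+\delta\qquad\textrm{for all }\zeta,\zeta'\in\supp\widehat F .
\]
A \textit{$(V,\nu,\delta)$-adapted density} is an integrable function $\rho=\sum_\theta|F_\theta|^2$, where the sum is countable and each $F_\theta$ is $(V,\nu,\delta)$-adapted. Fix an exponent $M_\circ$, large in terms of $n$ and $\bp$, and write
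\[
 w_{V,t}(x):=\nu^{\dim V}t^{-n/2}\big(1+t^{-1/2}(\nu|Px|+|\pi x|)\big)^{-M_\circ}.
\]

\begin{lemma}\label{lem: Laplacian}
Let $\rho\neq0$ be a $(V,\nu,\delta)$-adapted density, and suppose $\delta\sqrt t\leq\nu\leq1$. Then $u:=\rho*\gamma_t$ and $u^*:=\rho*w_{V,t}$ satisfy
\[
 u\lesssim u^*\qquad\textrm{and}\qquad t\,\Delta_V\sqrt u\geq-C\nu^2\sqrt{u^*}.
\]
\end{lemma}

\begin{proof}
Rescale so that $t=1$. We treat $\rho=|F|^2$; for a sum, one takes the direct sum of the maps $H$ defined below. Write $x=(y,z)\in V\times V^\perp$, with dual variables $(\tau,\xi)$. Let $\gamma^V$ and $\psi^2$ be the standard Gaussian densities on $V$ and $V^\perp$.

For $\zeta\in V^\perp$, choose measurably a point $(\tau_\zeta,\xi_\zeta)\in\supp\widehat F$ with $|\xi_\zeta-\zeta|$ within $1$ of its infimum. Then
\begin{equation}\label{eq: support}
 |\tau-\tau_\zeta|\leq2\nu(1+|\xi-\zeta|)\qquad\textrm{on }\supp\widehat F .
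\end{equation}
Let $F_\zeta$ and $\widetilde F_\zeta$ be obtained from $F$ by the Fourier multipliers $\widehat\psi(\xi-\zeta)$ and $\widehat\psi(\xi-\zeta)^{1/2}$. Define $H(x)\in L^2(V\times V^\perp)$ by
\[
 H(x)(y',\zeta):=\gamma^V(y')^{1/2}\,e^{-i\tau_\zeta\cdot y}\,F_\zeta(y-y',z).
\]
By Plancherel's theorem in $\zeta$, the function $\sqrt u$ is a constant multiple of $\|H\|$.

Applying $(-\Delta_V)^i$ to $H$, for $i=0,1$, applies the multiplier $|\tau-\tau_\zeta|^{2i}$ to $F_\zeta$. Let $\chi\in C_c^\infty(V)$ equal $1$ on the ball of radius $3$. By \eqref{eq: support}, the result is obtained from $\widetilde F_\zeta$ by the multiplier
\[
 \nu^{2i}\,m_i\Big(\frac{\tau-\tau_\zeta}\nu,\,\xi-\zeta\Big),\qquad m_i(a,b):=|a|^{2i}\,\chi\Big(\frac a{\sqrt{1+|b|^2}}\Big)\,\widehat\psi(b)^{1/2}.
\]
The functions $m_i$ are Schwartz. Hence the kernel of this multiplier is $O(\nu^{2i}w_{V,1})$, uniformly in $\zeta$. Also $\int|\widetilde F_\zeta|^2\,\ud\zeta$ is the convolution of $|F|^2$ with a Gaussian in $z$. By Cauchy--Schwarz,
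\[
 \|\Delta_V^iH\|^2\lesssim\nu^{4i}u^*,\qquad i=0,1 .
\]
It remains to use the elementary inequality $\Delta_V\|H\|\geq-\|\Delta_VH\|$.
\end{proof}

\subsection{Comparison of scales}
For densities $\rho_1,\dots,\rho_k$ and $r>0$, define
\[
 \cI(r):=\sup_{h_1,\dots,h_k\in\R^n}\int_{\R^n}\prod_{j=1}^k\Big(\frac1{|Q_r|}\int_{x+h_j+Q_r}\rho_j\Big)^{p_j}\,\ud x .
\]
The supremum disposes of tails. Suppose $0\leq W_j\lesssim r^{-n}(1+|x|/r)^{-M_\circ/2}$. Dominating $W_j$ by translates of $\chi_{Q_r}$ and using $p_j\leq1$, we get
\begin{equation}\label{eq: tails}
 \int_{\R^n}\prod_{j=1}^k(\rho_j*W_j)^{p_j}\lesssim\cI(r).
\end{equation}
By H\"older's and Young's inequalities, we also have the trivial bound
\begin{equation}\label{eq: trivial}
 \cI(r)\lesssim r^{-n(|\bp|-1)}\prod_{j=1}^k\|\rho_j\|_1^{p_j}.
\end{equation}

\begin{proposition}\label{prop: scales}
Let $(\bL,\bp)$, $D$ and $\beta$ be as in Theorem~\ref{thm: Fourier}. Let $0<r\leq R$ and $\Lambda\geq1$, and let $\rho_j$ be $(V_j,\nu,\Lambda/R)$-adapted densities. Then
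\[
 \cI(r)\lesssim_{\nu,\Lambda}(R/r)^{C\nu^{2\beta/D}}R^{-n(|\bp|-1)}\prod_{j=1}^k\|\rho_j\|_1^{p_j}.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem: reduction} and \eqref{eq: tails}, we may assume that $(V_j)$ is geometric. Let $t_\circ:=(\nu R/\Lambda)^2$. By \eqref{eq: trivial}, we may also assume that $r^2\leq t_\circ$.

Let $\sigma_j$ be any translate of $\rho_j\,\ud x$. Let $B(s)$ be the supremum of $\int\Pi_t$ over $t\geq s$ and over all such translates. Then $\cI(\sqrt s)\lesssim B(s)$, and \eqref{eq: tails} and \eqref{eq: trivial} give
\begin{equation}\label{eq: B trivial}
 B(s)\lesssim s^{-n(|\bp|-1)/2}\prod_{j=1}^k\|\rho_j\|_1^{p_j}.
\end{equation}

The last two terms in the bracket of Proposition~\ref{prop: identity} add up to
\[
 \frac{4\Delta_{V_j}\sqrt{u_j}}{\sqrt{u_j}}=2\Delta_{V_j}\log u_j+|P_j\nabla\log u_j|^2 .
\]
For $t\leq t_\circ$, Lemma~\ref{lem: Laplacian} and \eqref{eq: derivatives} bound this from below by
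\[
 -\frac Ct\min\Big\{1,\ \nu^2\Big(\frac{u_j^*}{u_j}\Big)^{1/2}\Big\}\geq-\frac{C\nu^{2\beta}}t\Big(\frac{u_j^*}{u_j}\Big)^{\beta/2}.
\]
Since $\beta/2\leq p_j$ and $u_i\lesssim u_i^*$, we have $\Pi\,(u_j^*/u_j)^{\beta/2}\lesssim\prod_i(u_i^*)^{p_i}$.

On a cube $Q$ of side $\sqrt t/\nu$, each $u_i^*$ is comparable to a function of $\pi_ix$. The Brascamp--Lieb inequality therefore gives
\[
 \int_Q\prod_{i=1}^k(u_i^*)^{p_i}\lesssim|Q|\prod_{i=1}^k\Big(\frac1{|Q|}\int_{CQ}u_i^*\Big)^{p_i}.
\]
Summing over $Q$ and using \eqref{eq: tails}, we find $\int\prod_i(u_i^*)^{p_i}\lesssim\cI(\sqrt t/\nu)\lesssim B(t)$.

Now integrate Proposition~\ref{prop: identity} in $t$ and let $\eta$ increase to $1$. We obtain
\[
 B(s)\leq B(t_\circ)+C\nu^{2\beta}\int_s^{t_\circ}B(t)\,\frac{\ud t}t,\qquad s\leq t_\circ .
\]
Gr\"onwall's inequality and \eqref{eq: B trivial} complete the proof.
\end{proof}

\subsection{The restriction estimates}
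Fix a Schwartz function $\phi$ with $\widehat\phi$ compactly supported and $|\phi|\geq1$ on $Q_2$. In both proofs we take
\[
 F_j:=\phi(\cdot/R)\,E_{S_j}f_j,\qquad\rho_j:=|F_j|^2 .
\]
The support of $\widehat F_j$ has diameter $O(1)$. So $\rho_j$ is dominated by its convolution with a rapidly decaying weight, and \eqref{eq: tails} shows that the integral to be estimated is $O(\cI(1))$.

\begin{proof}[Proof (of Theorem~\ref{thm: Fourier})]
The function $F_j$ is $(V_j,\nu,C/R)$-adapted. Plancherel's theorem on the translates of $V_j^\perp$ gives $\|\rho_j\|_1\lesssim R^{\dim V_j}\|f_j\|_2^2$. Apply Proposition~\ref{prop: scales} with $r=1$, and use \eqref{eq: scaling}.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm: local})]
As in \cite{BDH}, the relevant datum changes when the scale passes some $\mu_j^{-1}$. Put $p:=\frac1{k-1}$. After a fixed linear change of variables, we may assume that the $V_j$ are mutually orthogonal.

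Let $r<r'$ be consecutive elements of $\{1,\mu_1^{-1},\dots,\mu_k^{-1},R\}$. Set $U_j:=V_j$ if $\mu_j\leq1/r'$, and $U_j:=N_j$ otherwise. Then $F_j$ is $(U_j,C\nu,C/r')$-adapted. Let $U_0$ be the orthogonal complement of $U_1\oplus\dots\oplus U_k$, which has dimension
\[
 m:=n-k-\sum_{j\,:\,\mu_j\leq1/r'}m_j .
\]
We claim that
\begin{equation}\label{eq: step}
 \cI(r)\lesssim_\nu(r'/r)^{mp+C\nu^{2\beta}}\,\cI(r').
\end{equation}

Fix translations $h_j$ and a point $c$, and let $G_j:=\phi((\cdot-c)/r')F_j(\cdot+h_j)$. Split $G_1=\sum_\theta G_\theta$ by restricting the $U_0$ component of the frequency to cubes $\theta$ of side $1/r'$. The density $\widetilde\rho:=\sum_\theta|G_\theta|^2$ is $(U_0\oplus U_1,C\nu,C/r')$-adapted, and its integral is $\|G_1\|_2^2$. After multiplication by $\phi((\cdot-x)/r)$, each $G_\theta$ is orthogonal to all but $O((r'/r)^m)$ of the others. Hence
\[
 \int_{x+Q_r}|G_1|^2\lesssim(r'/r)^m\int\widetilde\rho\;|\phi((\cdot-x)/r)|^2 .
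\]
The tuple $(U_0\oplus U_1,U_2,\dots,U_k)$, with all exponents equal to $p$, is geometric. By \eqref{eq: tails} and Proposition~\ref{prop: scales},
\[
 \frac1{|Q_{r'}|}\int_{c+Q_{r'}}\prod_{j=1}^k\Big(\frac1{|Q_r|}\int_{x+h_j+Q_r}\rho_j\Big)^p\ud x\lesssim_\nu\Big(\frac{r'}r\Big)^{mp+C\nu^{2\beta}}\prod_{j=1}^k\Big(\frac{\|G_j\|_2^2}{(r')^n}\Big)^p .
\]
Integrating in $c$ and using \eqref{eq: tails} proves \eqref{eq: step}.

Multiply the inequalities \eqref{eq: step}, of which there are at most $k+1$. This gives
\[
 \cI(1)\lesssim_\nu R^{C\nu^{2\beta}}R^{(n-k)p}\Big(\prod_{j=1}^k\mu_j^{m_jp}\Big)\,\cI(R).
\]
Finally, $\|\rho_j\|_1\lesssim R\|f_j\|_2^2$ and $|\bp|-1=p$. So \eqref{eq: trivial} yields $\cI(R)\lesssim R^{(k-n)p}\prod_j\|f_j\|_2^q$.
\end{proof}

\section{Curves with a continuous tangent}

Here we prove the upper bounds in Theorem~\ref{thm: modulus}. Throughout, $p:=\frac1{n-1}$.

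\subsection{The endpoint estimate for frames}
Let $\alpha>1/2$. We may assume that all tubes meet $Q_1$. Let $\sigma_j$ be the average of the measures $\sigma_\Gamma$ over the curves of $\T_j$, and put
\[
 B:=\sup_{t\geq\delta^2}\int_{\R^n}\Pi_t .
\]
Since $\chi_T\lesssim\delta^{n-1}\sigma_\Gamma*\gamma_{\delta^2}$, it suffices to show that $B\lesssim1$. As in \eqref{eq: top}, $\int\Pi_t\lesssim_s1$ for $t\geq s$. In particular, $B$ is finite.

We freeze the frame locally. For a matrix $A$ with $\|A-I\|\leq1/10$, define
\[
 \Pi_t^A(x):=|\det A|\prod_{j=1}^n\Big(\int\gamma_t(A(x-z))\,(Av_j(z)\cdot e_j)\,\ud\sigma_j(z)\Big)^p .
\]
This is the density $\Pi_t$ associated with the images of the curves under $A$, pulled back by $A$. Comparing Gaussians, and differentiating in $A$ with the help of \eqref{eq: moments}, we have
\begin{equation}\label{eq: compare}
 \Pi_{t/2}\lesssim\Pi_t^A\lesssim\Pi_{2t},\qquad|\Pi_t^A-\Pi_t^{A'}|\lesssim\|A-A'\|\,\Pi_{4t}.
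\end{equation}
Let $A_c$ be the matrix with $A_cv_j(c)=e_j$ for all $j$. Let $\eta_r$ be a standard mollifier supported in the ball of radius $r$, and set
\[
 \cQ_r(t):=\iint\eta_r(x-c)\,\Pi_t^{A_c}(x)\,\ud x\,\ud c .
\]

After we apply $A_c$, the slope of a curve at the image of $z$ is $O(\omega(|z-c|))$. If $|x-c|\leq r$ and $\sqrt t\leq r$, this is $O(\omega(r)(1+|x-z|/\sqrt t))$. Proposition~\ref{prop: graphs} and \eqref{eq: compare} therefore give, for $\delta\leq\sqrt t\leq r$ and $r'\leq r$,
\[
 t\,\cQ_r'(t)\geq-C\big(\omega(r)^2+\sqrt t/r\big)B,\qquad|\cQ_r(t)-\cQ_{r'}(t)|\lesssim\omega(r)B .
\]

Let $r_0$ be small and $r_l:=r_0^{2^l}$. Use $\cQ_{r_l}$ in the range $r_{l+2}\leq\sqrt t\leq r_{l+1}$, changing the radius at the ends of the ranges. For $t\geq\delta^2$ in the $l$th range, we obtain
\[
 \cQ_{r_l}(t)\leq\cQ_{r_0}(r_1^2)+C\kappa B,\qquad\kappa:=\sum_{i\geq0}\big(\omega(r_i)^2\log(1/r_i)+r_i+\omega(r_i)\big).
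\]
By \eqref{eq: compare}, it follows that $B\leq C_{r_0}+C\kappa B$. Since $\alpha>1/2$, we have $\kappa\to0$ as $r_0\to0$. Fixing $r_0$ small gives $B\lesssim1$.

\subsection{General curves}
Let $\alpha<1/2$. Tile $Q_1$ by cubes $Q$ of side $r\sim\sqrt\delta$. We take $r$ small enough that, when a tube meets $Q$, the $\sqrt\delta$-neighbourhood of its curve contains $Q$. Let $\T_j(Q)$ be the set of tubes in $\T_j$ which meet $Q$.

Split $\T_j(Q)$ into $O(\omega(\delta)^{1-n})$ classes, in each of which the slopes near $Q$ lie within $O(\omega(\delta))$ of a fixed value. For each choice of $n$ classes, a linear map of bounded distortion turns the curves near $Q$ into $O(\omega(\delta))$-Lipschitz graphs over the axes. Theorem~\ref{thm: Kakeya}, rescaled, gives
\[
 \int_Q\prod_{j=1}^n\Big(\sum_{T\in\T_j}\chi_T\Big)^p\lesssim\omega(\delta)^{-C}\,\delta^{-C\omega(\delta)^2}\,\delta^n\prod_{j=1}^n(\#\T_j(Q))^p .
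\]
Also $\sum_Q\prod_j(\#\T_j(Q))^p\lesssim K(\sqrt\delta)\prod_j(\#\T_j)^p$. Thus, for small $\delta$,
\[
 \log K(\delta)\leq\log K(\sqrt\delta)+C(\log1/\delta)^{1-2\alpha}.
\]
Iteration gives the upper bound in Theorem~\ref{thm: modulus} b).

\section{The lattice example}

Throughout this section $n\geq3$. The \textit{graph} of a map $\Gamma\colon\R\to e_j^\perp$ is the curve $s\mapsto se_j+\Gamma(s)$.

\subsection{A single step}

\begin{lemma}\label{lem: lattice}
There is $c_\circ>0$ with the following property. For every integer $q\geq2$ there are an integer $M\leq32q^5$, a non-empty set $E\subseteq\Z^n\cap[0,M]^n$, and finite families $\cG_j$ of smooth maps $\Gamma\colon\R\to e_j^\perp$ such that:
\begin{enumerate}[i)]
\item $|\Gamma|\lesssim M$ and $|\Gamma'|+|\Gamma''|\lesssim1/q$. Moreover, $\Gamma=\Gamma(0)$ outside $[0,2M]$, and $\Gamma'=0$ within distance $1/4$ of $\Z$.
\item $|\Gamma(s)-\widetilde\Gamma(s)|\geq c_\circ$ for all $s$ and all distinct $\Gamma,\widetilde\Gamma\in\cG_j$.
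\item Every point of $E$ lies on a graph from each $\cG_j$.
\item $(\#E)^{n-1}\geq\big(1+\frac1{2q^2}\big)\prod_{j=1}^n\#\cG_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $n=3$. Set $L:=q^2+1$, $h:=qL$ and $M:=16q^2h$. Since $q^2\equiv-1$ modulo $L$, we have two descriptions of the lattices
\[
 \Lambda_\pm:=\{x\in\Z^2:x_1\equiv\pm qx_2\ \mathrm{mod}\ L\}=\{x\in\Z^2:x_2\equiv\mp qx_1\ \mathrm{mod}\ L\}.
\]
With $\Omega:=[h,M-h)^2$, define
\[
 E:=\big((\Lambda_+\cap\Omega)\times\{0\}\big)\cup\big((\Lambda_-\cap\Omega)\times\{h\}\big).
\]

Let $b\colon\R/2M\Z\to\R^2$ be a smooth closed curve with
\[
 b(\theta)=(\theta,0)\quad\textrm{and}\quad b(-\theta)=(\theta,h)\qquad\textrm{for }h\leq\theta\leq M-h .
\]
We join these two segments at each end by a fixed smooth U-turn, dilated by $h$. Then $|b'|+|b''|\lesssim1$, and $|b(\theta)-b(\theta')|\gtrsim1$ whenever $\theta$ and $\theta'$ are at least $1$ apart modulo $2M$. The first two families consist of the curves
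\[
 (x_2,x_3)=b\Big(\frac{iL+x_1}q\Big)\qquad\textrm{and}\qquad(x_1,x_3)=b\Big(\frac{iL-x_2}q\Big),
\]
where $i$ runs over the residues modulo $2Mq/L$. By the two descriptions of $\Lambda_\pm$, each family covers $E$.

Each integer row $\{x_2=\textrm{const}\}$ of $\Omega$ contains $(M-2h)/L$ points of each lattice, spaced $L$ apart. Match these points in order, and join each matched pair in $E$ by a line. This is the third family. Its slopes are at most $L/h=1/q$, and lines from the same row are parallel. We have
\[
 \#\cG_1=\#\cG_2=\frac{2Mq}L,\qquad\#\cG_3=\frac{(M-2h)^2}L,\qquad\#E=2\,\#\cG_3 .
\]
Consequently,
\[
 \frac{(\#E)^2}{\#\cG_1\,\#\cG_2\,\#\cG_3}=\Big(1-\frac1{8q^2}\Big)^2\Big(1+\frac1{q^2}\Big)\geq1+\frac1{2q^2}.
\]
Thus ii), iii) and iv) hold.

To obtain i), replace each map $\Gamma$ by $\Gamma\circ\vartheta$. Here $\vartheta\colon\R\to[0,M]$ is smooth with $|\vartheta'|+|\vartheta''|\lesssim1$. It vanishes outside $[0,2M]$, and it equals $\min\{i,2M-i\}$ within $1/4$ of each integer $0\leq i\leq2M$. This does not affect the other properties.

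If $n>3$, place the configuration in $\R^3\times\{0\}$. For $j\geq4$, take the $\#E$ lines parallel to $e_j$ through the points of $E$.
\end{proof}

\subsection{Iteration}
Let $q_1,\dots,q_N\geq2$ be integers, and let $M_m$, $E_m$ and $\cG_j^m$ be given by Lemma~\ref{lem: lattice} with $q=q_m$. Fix a smooth function $\chi$ which equals $1$ on the ball of radius $c_\circ/8$ and is supported in the ball of radius $c_\circ/4$. Put
\[
 X_j^m(x):=\sum_{\Gamma\in\cG_j^m}\chi\big(\pi_jx-\Gamma(x_j)\big)\,\Gamma'(x_j).
\]
By ii), each graph and its translates by small vectors in $e_j^\perp$ are integral curves of $e_j+X_j^m$. For a large constant $C_\circ$, set
\[
 \ell_0:=1,\qquad\ell_m:=\frac{\ell_{m-1}}{C_\circ M_m},\qquad\cE_m:=\ell_1E_1+\dots+\ell_mE_m,\qquad\cE_0:=\{0\},
\]
and define
\[
 v_j(x):=e_j+\sum_{m=1}^N\ \sum_{y\in\cE_{m-1}}X_j^m\Big(\frac{x-y}{\ell_m}\Big).
\]
A term of level $m$ is supported within $O(\ell_{m-1}/C_\circ)$ of its centre $y$. By i), all terms of lower level vanish there. So the terms have disjoint supports, and
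\begin{equation}\label{eq: field bounds}
 |v_j-e_j|\lesssim\max_m\frac1{q_m},\qquad|v_j(x)-v_j(x')|\lesssim\max_m\frac1{q_m}\min\Big\{1,\frac{|x-x'|}{\ell_m}\Big\}.
\end{equation}

Given $\Gamma_m\in\cG_j^m$ for each $m$, consider the integral curve of $v_j$ on which $\pi_jx=\sum_m\ell_m\Gamma_m(0)$ for large negative $x_j$. We claim that $\pi_jx$ returns to this value for large positive $x_j$. We also claim that the curve passes through $\sum_m\ell_my_m$ whenever each $y_m\in E_m$ lies on the graph of $\Gamma_m$.

This follows by induction on the number of levels. The offset $z:=\sum_{m\geq2}\ell_m\Gamma_m(0)$ has size $O(\ell_1/C_\circ)$. So the curve follows the graph of $\Gamma_1$, dilated by $\ell_1$ and translated by $z$, until it meets a copy of the finer levels centred at some point $\ell_1y_1$. By ii) and iii), $y_1$ then lies on the graph of $\Gamma_1$. By i), the curve arrives parallel to $e_j$, with offset $z$ from the centre. By the induction hypothesis, it visits the required points of that copy and leaves with the same offset.

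We obtain $\prod_m\#\cG_j^m$ integral curves of $v_j$ which cover $\cE_N$. This set consists of $\prod_m\#E_m$ points of $Q_1$, which are $\ell_N/2$-separated. By iv), the tubes of width $\delta\sim\ell_N$ about these curves satisfy
\begin{equation}\label{eq: gain}
 \int_{Q_1}\prod_{j=1}^n\Big(\sum_{T\in\T_j}\chi_T\Big)^{\frac1{n-1}}\gtrsim\exp\Big(c\sum_{m=1}^Nq_m^{-2}\Big)\,\delta^n\prod_{j=1}^n(\#\T_j)^{\frac1{n-1}}.
\end{equation}
The same holds for all smaller $\delta$, since the curves pass exactly through $\cE_N$.

\subsection{The lower bounds}

\begin{proof}[Proof (of Theorem~\ref{thm: sharp})]
The upper bound is a case of Theorem~\ref{thm: Kakeya}. For the lower bound, take every $q_m$ equal to $\lceil C/\nu\rceil$. By \eqref{eq: field bounds}, the curves are $\nu$-Lipschitz graphs. Dilate by $R:=\ell_N^{-1}$, and note that $\log R\lesssim N\log(1/\nu)$. By \eqref{eq: gain}, the loss in \eqref{eq: MK} is at least a constant times
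\[
 e^{cN\nu^2}\geq R^{c'\nu^2/\log(1/\nu)}.
\]
Now let $N\to\infty$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm: modulus})]
Only the lower bounds remain. Let $\alpha\leq1/2$, and take
\[
 q_m:=\big\lceil C_1(m\log(m+1))^\alpha\big\rceil
\]
with $C_1$ large. Then $\log(1/\ell_m)\lesssim m\log(C_1m)$. So $q_m^{-1}/\omega(\ell_m)$ is as small as we please, uniformly in $m$. Since $\omega(\ell)\min\{1,r/\ell\}\lesssim\omega(r)$, the bounds \eqref{eq: field bounds} show that the fields satisfy \eqref{eq: frame}. They also show that the curves are admissible for $K(\delta)$.

The series $\sum_mq_m^{-2}$ diverges. By \eqref{eq: gain}, both $K^{\mathrm{fr}}$ and $K$ are unbounded, which completes the proof of a).

For b), let $N$ be the largest integer with $\ell_N\geq\delta$. Then $N\log N\sim\log1/\delta$, and for $\alpha<1/2$,
\[
 \sum_{m=1}^Nq_m^{-2}\gtrsim\frac{(N\log N)^{1-2\alpha}}{\log N}\gtrsim\frac{(\log1/\delta)^{1-2\alpha}}{\log\log1/\delta}.\qedhere
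\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bejenaru} I. Bejenaru, \emph{The multilinear restriction estimate: almost optimality and localization}, Math. Res. Lett. \textbf{29} (2022).

\bibitem{BDH} D. Beltran, J. Duncan and J. Hickman, \emph{Localised variants of multilinear restriction}, Publ. Mat. \textbf{70} (2026), 133--160.

\bibitem{BBBCF} J. Bennett, N. Bez, S. Buschenhenke, M. G. Cowling and T. C. Flock, \emph{On the nonlinear Brascamp--Lieb inequality}, Duke Math. J. \textbf{169} (2020), 3291--3338.

\bibitem{BBFL} J. Bennett, N. Bez, T. C. Flock and S. Lee, \emph{Stability of the Brascamp--Lieb constant and applications}, Amer. J. Math. \textbf{140} (2018), 543--569.

\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ and T. Tao, \emph{The Brascamp--Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. \textbf{17} (2008), 1343--1415.

\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. \textbf{196} (2006), 261--302.

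\bibitem{BC} S. Brazitikos and A. Carbery, \emph{Factorisation, Brascamp--Lieb and multilinear Kakeya via optimal mass transport}, arXiv:2612.38910.

\bibitem{CLL} E. A. Carlen, E. H. Lieb and M. Loss, \emph{A sharp analog of Young's inequality on $S^N$ and related entropy inequalities}, J. Geom. Anal. \textbf{14} (2004), 487--520.

\bibitem{Guth10} L. Guth, \emph{The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture}, Acta Math. \textbf{205} (2010), 263--286.

\bibitem{Guth15} L. Guth, \emph{A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. \textbf{158} (2015), 147--153.

\bibitem{HJ} Y. He and C. Jian, \emph{Endpoint curved Kakeya--Brascamp--Lieb inequalities and low regularity}, arXiv:2612.20799.

\bibitem{Tao} T. Tao, \emph{Sharp bounds for multilinear curved Kakeya, restriction and oscillatory integral estimates away from the endpoint}, Mathematika \textbf{66} (2020), 517--576.

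\bibitem{Zhang} R. Zhang, \emph{The endpoint perturbed Brascamp--Lieb inequalities with examples}, Anal. PDE \textbf{11} (2018), 555--581.

\end{thebibliography}

\end{document}
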